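\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newenvironment{Proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\M{\mathbf{M}}
\def\d{\partial}
\def\f{\phi}
\def\e{\epsilon}
\def\Hm{\mathcal{H}}
\def\Nb{\mathcal{N}}
\def\K{\mathcal{K}}
\def\B{\mathcal{B}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\Q{\mathcal{Q}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{On Maps of Least Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
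Let $M$ be a compact connected oriented manifold of dimension $N\ge 3$ with non-empty boundary. The parametric Plateau problem asks for a Lipschitz map $M\to\R^n$ of least volume with given boundary values. We prove that it has a solution for all smooth boundary values if and only if $n\le N+1$. In codimension one we parametrise by $M$, without cancellation, every mass-minimising current bounded by a $C^2$ map, whatever its singularities. The parametrisation is assembled from infinitely many regular pieces by means of thin maps, that is, maps whose differential has rank less than $N$. In higher codimension we show that branch points obstruct the existence of a solution.
\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification} {\it 49Q05 (primary); 49Q15, 53C23 (secondary)}

\tableofcontents

\section*{Introduction}

Plateau's problem can be posed for maps or for currents, and it is natural to ask when a solution of the second kind yields one of the first. Let $M$ be a compact connected oriented $N$-manifold with boundary, and let $f\colon\d M\to\R^n$. The parametric problem is to minimise the volume, counted with multiplicity, among Lipschitz extensions $M\to\R^n$ of $f$. For the 2-disk this goes back to Douglas and Rad\'o \cite{D,R}. For $N\ge3$, White \cite{W1,W2} proved that the infimum is the least mass of an integral current bounded by $f$, and obtained minimising maps from minimising currents which are regular enough to be triangulated. By regularity theory, including \cite{HS}, this solves the problem for smoothly embedded boundaries in $\R^{N+1}$ when $N\le6$. General minimising currents are not known to be triangulable. As far as we know, it has remained open whether the infimum is always attained, even in codimension one.

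In this article we answer this question for smooth boundary maps and all $N\ge3$. Our main result (Theorem \ref{main}) says that in $\R^{N+1}$ the infimum is attained for every $f$ of class $C^2$. There is no upper bound on $N$, and $f$ need not be an embedding or an immersion. In fact every minimising current bounded by $f$ is the image of a minimising map. On the other hand, whenever $n\ge N+2$ there is a $C^\infty$ map $f$ for which the infimum is not attained (Theorem \ref{counter}).

The idea behind the existence proof comes from the work of Faria Martins and Picken on two-dimensional holonomy \cite{FMP}. They identify surfaces which differ by a \emph{thin} homotopy, one that sweeps out no volume, extending the notion for loops in \cite{CP}. To compose such surfaces they prove a filling lemma: a 2-sphere of rank at most one bounds a ball of rank at most two. Their proof uses a measure zero argument to place the sphere in a low-dimensional skeleton, and contracts it there. We apply this mechanism at every scale. The outcome (Theorem \ref{thin}) is that a Lipschitz sphere over which all differential forms integrate to zero has a thin filling, with a uniform bound on the Lipschitz constant. Since thin maps cost no volume, we may then cut a minimising hypersurface into infinitely many graphs and join them up inside $M$.

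Several other ingredients have a history. The use of the Hurewicz theorem to cancel volume is White's. Bischoff and Lee \cite{BL} use it to construct thin null-homotopies of piecewise linear surfaces with trivial signature. Building a Lipschitz map of low rank on a cube with nested holes is an idea of Kaufman \cite{K}, developed by Wenger and Young \cite{WY}. Projection to a skeleton from well chosen centres is due to Federer and Fleming \cite{FF}, and comparing the projections at successive scales is a technique found, for instance, in \cite{Y}.

The example of non-existence is given in \ref{nonex}. It is built from complex curves with many branch points, a source of examples also exploited in \cite{DDH}. Its boundary map is not an embedding, and we do not settle the case of embedded boundaries in higher codimension. Four technical lemmas are proved in the appendix.

\section{Preliminaries}

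Throughout, $N\ge3$, $m=N-1$ and, unless stated otherwise, $n\ge N$. We fix a compact connected oriented Riemannian $N$-manifold $M$ with $\d M\ne\emptyset$. We put $I=[0,1]$ and write $\Nb_r(X)$ for the $r$-neighbourhood of a set $X$. A \emph{scale} is a number $2^{-j}$, where $j\ge0$ is an integer, and sums over $s$ or $t$ run over scales. The letter $C$ denotes constants which depend on $N$, on $n$ and on the constants in the hypotheses. Further dependence is shown by a subscript.

\subsection{Results and notation from geometric measure theory}

\subsubsection{Currents and volume}\label{cv}

Our references are \cite{F,S}. Integral currents have compact support. The mass and the mass measure of $T$ are $\M(T)$ and $\|T\|$. If $F$ is a Lipschitz map from a compact oriented manifold to $\R^n$, then $[F]$ is the push-forward of the fundamental current.

Suppose that the domain has dimension $N$. Then $\Vol(F)=\int JF$, where $JF$ is the $N$-dimensional Jacobian. The image under $F$ of the measure $JF\,dx$ dominates $\|[F]\|$, so that $\M([F])\le\Vol(F)$. If $F_j\to F$ uniformly, with bounded Lipschitz constants, then $[F_j]\to[F]$, and volume is lower semicontinuous on each open subset of the domain.

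\begin{Definition}[Thin map]
A Lipschitz map on an $N$-dimensional domain is thin if its differential has rank at most $m$ almost everywhere.
\end{Definition}

A thin map has zero volume and zero current. By the area formula, a composite of Lipschitz maps passing through an $m$-dimensional polyhedron is thin.

\subsubsection{The deformation theorem}\label{def}

We need the following case of \cite[4.2.9]{F}. Let $P$ be an integral polyhedral $m$-cycle and let $t>0$. Then $P=P_t+\d S_t$, where $P_t$ is an integer combination of $m$-faces of a cubical grid of side $t$, and $S_t$ is an integral Lipschitz chain. Both are supported in $\Nb_{Ct}(\spt P)$, and
$$\M(P_t)\le C\M(P),\qquad \M(S_t)\le Ct\,\M(P).$$

\subsubsection{Minimising currents}\label{min}

An integral $N$-current $T$ is \emph{minimising} if it has least mass among those with boundary $\d T$. Every integral $m$-cycle bounds a minimising current, and $\spt T$ lies in the convex hull of $\spt\d T$.

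Flow $T$ along a vector field and add the cylinder swept out by $\d T$. Comparing masses shows that the first variation of $T$ is bounded by the measure $\|\d T\|$. The monotonicity formula \cite[5.1]{A} therefore gives
\begin{equation}\label{mono}
r^{-N}\|T\|(B(x,r))\le\int_r^\infty \rho^{-N}\|\d T\|(B(x,\rho))\,d\rho
\end{equation}
for every ball, as well as
\begin{equation}\label{lower}
\|T\|(B(x,r))\ge r^N/C\quad\text{if }x\in\spt T\text{ and }B(x,r)\cap\spt\d T=\emptyset.
\end{equation}
In particular $\Hm^{N+1}(\spt T)=0$ when $\d T=[f]$ for a Lipschitz map $f$.

\subsubsection{Minimising hypersurfaces}\label{hyp}

Let $n=N+1$, let $T$ be minimising, and suppose that $B(y,20d)$ misses $\spt\d T$. In this ball $T$ is a sum of minimising boundaries of sets, and $\|T\|$ is the sum of their mass measures; see \cite[\S\S27, 37]{S}. We call their oriented supports the \emph{sheets} of $T$. A sheet $S$ satisfies
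$$r^N/C\le\Hm^N(S\cap B(x,r))\le Cr^N\quad\text{for }x\in S\cap B(y,10d),\ r\le 5d.$$

For $x\in S\cap B(y,4d)$, let $r(x)$ be the supremum of those $r\in[0,d]$ such that $S$ coincides in $B(x,r)$ with the graph of a 1-Lipschitz function on a hyperplane. Then, for $0<t\le d$,
\begin{equation}\label{CN}
\{x\colon r(x)\le t\}\text{ can be covered by }C(d/t)^m\text{ balls of radius }t.
\end{equation}
This is a weak form of the estimate of Cheeger and Naber \cite{CN} for the regularity scale of minimising hypersurfaces, where any exponent greater than $\max(N-7,0)$ is obtained in place of $m$. They define the regularity scale by a curvature bound. This suffices, since by compactness and De Giorgi's theorem a minimising boundary with curvature at most $1/r$ in $B(x,r)$ is a single graph in $B(x,r/C)$.

\subsection{Cells and spheres}

\begin{Definition}[Cells and spheres]
A cell is a Lipschitz map $I^m\to\R^n$, and a sphere is a Lipschitz map $\d I^N\to\R^n$. Either has size $s$ if its Lipschitz constant is at most $Cs$. The weight of a sphere $\f$ is $|\f|=\Lip(\f)^m$, and its position is $\f(0)$. It is based at $b$ if it equals $b$ outside the face $I^m\times\{0\}$.
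\end{Definition}

We write $-\f$ for the sphere obtained by exchanging the first two coordinates, so that $[-\f]=-[\f]$. When we call a current a sum of cells or of spheres, we mean the sum of their currents.

\subsubsection{Three operations}\label{ops}

\emph{Change of base point.} Given a sphere $\f$ and a point $b$, run along the segment from $b$ to $\f(0)$ and then around $\f$, as one does in homotopy theory. This gives a sphere based at $b$, with the same current, and with Lipschitz constant at most $C(\Lip(\f)+|b-\f(0)|)$.

\emph{Sums.} Countably many dyadic cubes of total volume at most 1 can be packed into the unit cube, by placing them in decreasing order. Let $\f_i$ be spheres based at $b$, and let $w_i\ge|\f_i|$ be positive numbers with finite sum $w$. Place each $\f_i$ on a subcube of $I^m\times\{0\}$ of side comparable to $(w_i/w)^{1/m}$, and extend by the constant $b$. The resulting sphere $\sum\f_i$ has current $\sum[\f_i]$ and weight at most $Cw$. Spheres without a common base point are added after a change of base point.

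\emph{Cones.} Suppose that an $m$-cycle $Z$ is a sum of $k$ cells of size $s$ lying in $B(b,Cs)$. Take the boundary of the cone from $b$ over each cell. The side faces add up to the cone over $\d Z=0$. Hence $Z$ is a sum of $k$ spheres of size $s$, which we may base at $b$.

\subsubsection{Perforated cubes}\label{perf}

A \emph{perforated cube} $\Omega$ is obtained from $I^N$ by removing the interiors of finitely many disjoint closed cubes, the \emph{holes}, which lie in its interior and are parallel to it. Each hole is identified with $I^N$ by a homothety. Thus a Lipschitz map on $\Omega$ has an \emph{outer sphere} and some \emph{inner spheres}.

\begin{Lemma}\label{holes}
Let $A=2\cdot4^N$. For each $J$ there is a finite list of perforated cubes with the following property. Given at most $J$ numbers $r_j\ge0$ with $\sum r_j^N\le1/A$, some member of the list has one hole for each $j$, of side at least $r_j$, and its holes have total volume at most $1/2$.
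\end{Lemma}
\begin{Proof}
Round $\max(r_j,(AJ)^{-1/N})$ up to a scale $r_j'$. Cubes of side $2r_j'$ have total volume at most 1. Pack them into $I^N$ and shrink each by half about its centre.
\end{Proof}

We will perforate $I^N$, then perforate some of its holes and fill the others, and so on, always with holes of relative volume at most $1/2$. Suppose that we are given $K$-Lipschitz maps on all the pieces, agreeing on common boundaries. Filling the holes of the $j$-th generation by Kirszbraun's theorem gives a $K$-Lipschitz map on $I^N$, and these maps converge uniformly. The limit is $K$-Lipschitz and extends the given maps, whose domains cover almost all of $I^N$.

\subsubsection{Contracting in a skeleton}

The next lemma plays the part of the filling lemma of \cite{FMP}. It is the topological reason for assuming $N\ge3$.

\begin{Lemma}\label{hur}
Let $\Omega$ be a perforated cube and let $X$ be a compact Euclidean polyhedron of dimension $m$. Let $a\colon\d\Omega\to X$ be a Lipschitz map with $a_*[\d\Omega]=0$ in $H_m(X;\Z)$. There is a constant $K=K(\Omega,X,a)$ such that, for every Lipschitz $u\colon X\to\R^n$, the map $u\circ a$ has a thin $K\Lip(u)$-Lipschitz extension to $\Omega$.
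\end{Lemma}
\begin{Proof}
Let $X^+$ be the union of $X$ with the cone over its $(m-1)$-skeleton. This is an $m$-dimensional polyhedron with the homotopy type of a wedge of $m$-spheres. Since $m\ge2$, the only obstruction to extending $a$ to a map $\Omega\to X^+$ lies in $H^N(\Omega,\d\Omega;\pi_m(X^+))\cong H_m(X^+)$, and it equals $a_*[\d\Omega]=0$. As $X^+$ is a Lipschitz neighbourhood retract, there is a Lipschitz extension. Compose it with a Kirszbraun extension of $u$ to $X^+$.
\end{Proof}

\section{Maps of least volume}

\subsection{Thin fillings}

This subsection is devoted to the following result and its first consequences.

\begin{Theorem}\label{thin}
Every sphere $f$ with $[f]=0$ has a thin extension $I^N\to\R^n$ with Lipschitz constant at most $C\Lip(f)$.
\end{Theorem}

\subsubsection{Reduction to smaller spheres}

\begin{Lemma}\label{step}
There is a constant $K=K(N,n)$ such that every 1-Lipschitz sphere $f$ with $[f]=0$ is the outer sphere of a thin $K$-Lipschitz map on a perforated cube, with the following properties. The holes have total volume at most $1/2$. Each inner sphere $H$ has $[H]=0$, and $\Lip(H)$ is at most the side of its hole.
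\end{Lemma}
\begin{Proof}
We may assume $f(0)=0$. Fix $q\in(1,N/m)$. We will choose a small $\eta$, and then a small $\delta$, depending only on $N$ and $n$.

Let $\K_\delta$ be a fixed periodic triangulation of $\R^n$, scaled by $\delta$. Triangulate $\d I^N$ by at most $C\delta^{-m}$ simplices $c$, of fixed shapes and diameter comparable to $\delta$, finely enough for $f$ to have a simplicial approximation $f_0\colon\d I^N\to\K_\delta$. Restrict the straight line homotopy between $f$ and $f_0$ to $\d(c\times I)$. This gives spheres $Z_c$ of size $\delta$, which we orient so that
$$0=[f]=[f_0]+\sum_c[Z_c].$$

Apply Lemma \ref{proj} to the faces of all the $Z_c$. For a suitable choice of centres we obtain integers $k_c\ge1$ and decompositions
$$[Z_c]=P_c+\sum_\sigma D_\sigma[Z_c],\qquad \sum_c k_c^q\le C\delta^{-m}.$$
Here $\sigma$ runs over the simplices within $C\delta$ of $Z_c$. Each $D_\sigma[Z_c]$ is a sum of at most $Ck_c$ spheres of size $\delta$ based in $\sigma$. The cycle $P_c$ consists of at most $Ck_c$ simplices within $C\delta$ of $Z_c$. As $[f_0]$ lies in the $m$-skeleton, we have
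$$\sum_c D_\sigma[Z_c]=0\ \text{ for each }\sigma,\qquad \sum_cP_c=-[f_0].$$
Up to translation there are boundedly many subcomplexes of diameter $C\delta$. By filling a basis of the cycles in each, we write $P_c=\sum_i\d\tau_{c,i}$, with at most $Ck_c$ oriented $N$-simplices $\tau_{c,i}$ within $C\delta$ of $Z_c$.

For each $\sigma$, apply Lemma \ref{split}, rescaled, to the cycles $D_\sigma[Z_c]$. This gives spheres $W_{c,\sigma,j}$, where $j\le C_\eta$, with base points within $C\delta$ of $\sigma$ and independent of $c$. Put
$$H_{\sigma,j}=\sum_cW_{c,\sigma,j},\qquad H_c=Z_c-\sum_i\d\tau_{c,i}-\sum_{\sigma,j}W_{c,\sigma,j},$$
the second sum being based at the position of $Z_c$. All these spheres have zero current.

Let $k_\sigma$ be the sum of the $k_c$ over those $c$ which contribute to $\sigma$. Each $c$ contributes to boundedly many $\sigma$, so $\sum k_\sigma\le C\delta^{-m}$. The estimates of Lemma \ref{split} give
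\begin{align*}
\sum_{\sigma,j}|H_{\sigma,j}|^q&\le \delta^{mq}\sum_\sigma\big(C\eta^{q-1}k_\sigma^q+C_\eta\big)\le C\eta^{q-1}+C_\eta\delta^{m(q-1)},\\
\sum_c|H_c|^q&\le C_\eta\delta^{mq}\sum_ck_c^q\le C_\eta\delta^{m(q-1)}.
\end{align*}
Since $mq<N$, we can fix $\eta$ and then $\delta$ so that $\sum\Lip(H)^N\le1/(2A)$, where $H$ runs over both families.

All the spheres involved are now bounded in number, weight and position. In forming the sums $H$, round the numbers $w_i$ of \ref{ops} up to multiples of a small fixed constant. We keep $\sum\Lip(H)^N\le1/A$, and only finitely many arrangements of subcubes occur. Choose $\Omega$ by Lemma \ref{holes}, with one hole for each $H$.

It remains to define the thin map. Cut off two successive collars of $\d I^N$ which miss the holes. On the inner boundaries of these collars prescribe the spheres
$$f_1=f_0+\sum_cZ_c,\qquad f_2=-\sum_{c,i}\d\tau_{c,i}+\sum_cZ_c,$$
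based at $0$ and formed with equal subcubes. We apply Lemma \ref{hur} three times, each time including in $X$ an arc for every change of base point.
\begin{enumerate}
\item Between $f$ and $f_1$, take the $m$-skeleton of the product complex $\d I^N\times I$, with $u$ the straight line homotopy.
\item Between $f_1$ and $f_2$, take a bounded part of the $m$-skeleton of $\K_\delta$, and one copy of $\d I^N$ for each $Z_c$.
\item Between $f_2$ and the spheres $H$, take one copy of $\d I^N$ for each $Z_c$, each $\d\tau_{c,i}$ and each $W_{c,\sigma,j}$.
\end{enumerate}
The homology condition holds by construction in the first and third cases, and because $[f_0]=-\sum\d\tau_{c,i}$ in the second. Only finitely many triples $(\Omega,X,a)$ occur, and $\Lip(u)$ is bounded. This gives $K$.
\end{Proof}

\begin{Proof}[Proof of Theorem \ref{thin}]
Normalise so that $\Lip(f)\le1$ and apply Lemma \ref{step}. If a hole has side $r$ and sphere $H$, the lemma applies again to $H/r$. After rescaling, it gives a thin $K$-Lipschitz map on a perforation of that hole. Continue in this way and pass to the limit as in \ref{perf}.
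\end{Proof}

\subsubsection{Gluing}

\begin{Corollary}\label{glue}
Let $\Omega$ be a perforated cube with $J$ holes. Let $\psi_0,\dots,\psi_J$ be $L$-Lipschitz spheres, positioned within $L$ of each other, with $[\psi_0]=\sum_{j\ge1}[\psi_j]$. Then there is a thin $C_\Omega L$-Lipschitz map on $\Omega$ with outer sphere $\psi_0$ and inner spheres $\psi_1,\dots,\psi_J$.
\end{Corollary}
\begin{Proof}
Make one more hole and give it the sphere $\psi_0-\sum_{j\ge1}\psi_j$. Apply Lemma \ref{hur}, with $X$ a union of spheres and arcs. Then fill the extra hole by Theorem \ref{thin}.
\end{Proof}

\begin{Corollary}\label{toM}
Let $f\colon\d M\to\R^n$ and $G_1,\dots,G_J\colon I^N\to\R^n$ be Lipschitz maps with $[f]=\sum\d[G_j]$. Then $f$ has a Lipschitz extension $F$ to $M$ with $[F]=\sum[G_j]$ and $\Vol(F)=\sum\Vol(G_j)$.
\end{Corollary}
\begin{Proof}
Triangulate $M$ and remove the interior of one $N$-simplex $\Delta$. Since $M$ is connected, the other $N$-simplices can be collapsed one at a time across interior faces. This gives a Lipschitz retraction of the complement onto an $m$-dimensional subcomplex containing $\d M$. Its composite with any Lipschitz extension of $f$ is thin, so the sphere induced on $\d\Delta$ has current $[f]$. Identify $\Delta$ with $I^N$, place the $G_j$ in holes, and apply Corollary \ref{glue}.
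\end{Proof}

We will need White's formula \cite{W1}, which says that, for Lipschitz $f$,
\begin{equation}\label{white}
\inf\{\Vol(F)\colon F|_{\d M}=f\}=\min\{\M(T)\colon\d T=[f]\}.
\end{equation}
For completeness we deduce it from the above. The inequality $\ge$ is clear. Let $T$ be minimising and let $\e>0$. By rectifiability there are finitely many Lipschitz maps $G_j$ on $I^N$ such that $\sum\Vol(G_j)\le\M(T)+\e$ and $R=T-\sum[G_j]$ has mass at most $\e$. As $s\to0$, the cycle $\d R$ is a sum of $O(s^{-m})$ cells which are $s$-Lipschitz. By Lemma \ref{local} it is a sum of $C\e s^{-N}+O(s^{-m})$ spheres of size $s$. The cones over these have total volume at most $C\e+O(s)$, and Corollary \ref{toM} gives the other inequality.

\subsection{Existence in codimension one}\label{exist}

We now prove the main theorem.

\begin{Theorem}\label{main}
Let $M$ be a compact connected oriented smooth manifold of dimension $N\ge3$ with non-empty boundary. Let $f\colon\d M\to\R^{N+1}$ be of class $C^2$, and let $T$ be a minimising current with $\d T=[f]$. Then $f$ has a Lipschitz extension $F\colon M\to\R^{N+1}$ with
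$$[F]=T,\qquad\Vol(F)=\M(T).$$
In particular $F$ has least volume among all Lipschitz extensions of $f$.
\end{Theorem}

Existence in $\R^n$ for $n\le N$ follows, since orthogonal projection does not increase volume. In the remainder of \ref{exist} we have $n=N+1$, and constants may also depend on $f$ and $T$. Put $\Gamma=f(\d M)$. After a similarity, $\Gamma$ and $\spt T$ lie in the interior of $Q_0=[0,1)^n$.

\subsubsection{The boundary does not concentrate}

Let $h$ be a component of $f$ and let $a\in\R$. Let $h_r$ be the truncation of $h-a$ to $[-r,r]$. Integration by parts on the closed manifold $\d M$ gives
$$\int_{|h-a|<r}|\nabla h|^2=\int\nabla h_r\cdot\nabla h\le r\int|\Delta h|.$$
Since $m\ge2$, it follows that for every ball
\begin{equation}\label{morrey}
\|\d T\|(B(x,r))\le\int_{f^{-1}(B(x,r))}|Df|^m\le Cr.
\end{equation}

Divide $\d M$ into finitely many smooth cubes. Given a scale $s$, divide each of them into the maximal dyadic subcubes $E$ whose side $d$ satisfies $d\,(\sup_E|Df|+d)\le s$. The restrictions of $f$ to these are cells of size $s$, and $d\le\sqrt s$. Because $Df$ is Lipschitz, maximality gives $s\le Cd\,(|Df|+\sqrt s)$ on $E$. Hence $s^m\le C\int_E(|Df|+\sqrt s)^m$. Summing over $E$ and using (\ref{morrey}), we obtain:

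\begin{Lemma}\label{bdry}
For each scale $s$, the current $\d T$ is a sum of at most $Cs^{-m}$ cells of size $s$. At most $Crs^{-m}$ of them meet any given ball of radius $r\ge s$.
\end{Lemma}

\subsubsection{The density of $T$}

Fix $p$ with $N/m<p<m/(m-1)$, and put $\alpha=1-1/p$. Note that $\alpha<1/2$.

\begin{Lemma}\label{dens}
For every scale $\ell$, with $D$ running over the dyadic cubes of side $\ell$,
$$\sum_D\big(\ell^{-N}\|T\|(D)\big)^p\ell^N\le C.$$
Moreover $\|T\|(\Nb_r(\Gamma))\le Cr^\alpha$ for all $r>0$.
\end{Lemma}
\begin{Proof}
We adapt Hedberg's argument for Riesz potentials \cite{H}. Put $\theta(x,r)=r^{-N}\|T\|(B(x,r))$ and $\theta^*(x)=\sup_r\theta(x,r)$. If $\theta^*(x)>\Lambda$, choose $r$ such that $\theta(x,r)>\Lambda$, while $\theta(x,\rho)\le\Lambda$ for $\rho\ge2r$.

By (\ref{morrey}), the part of the integral in (\ref{mono}) beyond $\rho_0=C\Lambda^{-1/(m-1)}$ is at most $\Lambda/2$. So some $\rho\in(r,\rho_0)$ satisfies $\rho^{-N}\|\d T\|(B(x,\rho))\ge\Lambda/(2\rho_0)$. For this $\rho$,
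$$\|T\|(B(x,5\rho))\le\Lambda(5\rho)^N\le C\rho_0\|\d T\|(B(x,\rho)).$$
Vitali's covering lemma gives $\|T\|\{\theta^*>\Lambda\}\le C\Lambda^{-1/(m-1)}$. Since $p-1<1/(m-1)$, the integral $\int(\theta^*)^{p-1}d\|T\|$ is finite. A multiple of it bounds the sum in the statement. The last claim follows from H\"older's inequality, because $\Nb_\ell(\Gamma)$ meets at most $C\ell^{-m}$ of the cubes $D$.
\end{Proof}

\subsubsection{Tiling $T$}

\begin{Lemma}\label{tiles}
There are scales $s_i$ and maps $G_i\colon I^N\to\R^n$, called tiles, such that the maps $G_i/s_i$ are uniformly bi-Lipschitz and:
\begin{enumerate}
\item $T=\sum[G_i]$ and $\M(T)=\sum\Vol(G_i)$;
\item for each scale $s$, the tiles with $s_i\le s$ have total volume at most $Cs^\alpha$, and their images can be covered by $Cs^{\alpha-N}$ balls of radius $s$.
\end{enumerate}
\end{Lemma}
\begin{Proof}
Cover $\spt T\setminus\Gamma$ by a sequence of balls $B(y_a,d_a)$ centred on it, with $d_a=\dist(y_a,\Gamma)/100$, such that the balls $B(y_a,d_a/5)$ are disjoint. The balls $B(y_a,50d_a)$ have bounded overlap, and those which meet have comparable radii. Let $\mu_a=\|T\|(B(y_a,50d_a))$. By averaging, choose an open ball $B_a$ about $y_a$, of radius between $d_a$ and $2d_a$, with
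$$\|T\|(\Nb_s(\d B_a))\le C(s/d_a)^{1/2}\|T\|(B(y_a,4d_a))\quad\text{for all }s\le d_a.$$
The open sets $A_a=B_a\setminus\bigcup_{b<a}\overline{B_b}$ are disjoint and cover $\|T\|$-almost everything. They satisfy $\|T\|(\Nb_s(\d A_a))\le C(s/d_a)^{1/2}\mu_a$ for $s\le d_a$.

Fix $a$, and drop it from the notation. At most $C\mu d^{-N}$ sheets meet $A_a$. Let $S$ be one of them. Cover the points of $S\cap A_a$ with $r(x)>0$ by a sequence of balls $B(x_j,r(x_j)/(10N))$, centred at such points, whose concentric fifths are disjoint. Let $U_j\subset S$ be the graph over the open cube of side $r(x_j)/(5N)$ centred below $x_j$. The sets $O_j=(U_j\cap A_a)\setminus\bigcup_{i<j}\overline{U_i}$ are disjoint graphs over open sets, and by (\ref{CN}) they cover almost all of $S\cap A_a$. Divide the base of each $O_j$ into maximal dyadic cubes. The tiles are the graphs over these cubes, oriented as $S$. Property 1 holds.

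Let $s\le d$. By maximality, a tile in $S\cap A_a$ with $s_i\le s$ lies within $Cs$ of $(S\cap\d A_a)\cup\bigcup_j\d U_j$. By (\ref{CN}), at most $C(d/t)^m$ indices $j$ have $r(x_j)$ comparable to $t$. If $t>s$, each corresponding $\d U_j$ is covered by $C(t/s)^m$ balls of radius $s$. All the $U_j$ with $r(x_j)\le s$ are together covered by $C(d/s)^m$ such balls. So $\bigcup_j\d U_j$ is covered by
$$C(d/s)^m\big(1+\log(d/s)\big)\le C(d/s)^{N-1/2}$$
balls of radius $s$. By the lower density bound, $S\cap\d A_a$ is covered by $Cs^{-N}\Hm^N(S\cap\Nb_s(\d A_a))$ such balls. Sum over the sheets, and use the upper density bound on each. We find that the tiles in $A_a$ with $s_i\le s$ have volume at most $C(s/d)^{1/2}\mu$, and are covered by $Cs^{-N}(s/d)^{1/2}\mu$ balls of radius $s$.

Now sum over $a$. By Lemma \ref{dens}, the $\mu_a$ with $d_a$ comparable to $t$ add up to at most $Ct^\alpha$, and $\sum_{t\ge s}(s/t)^{1/2}t^\alpha\le Cs^\alpha$. The sets $A_a$ with $d_a<s$ lie in $\Nb_{Cs}(\Gamma)$, which has mass at most $Cs^\alpha$ and is covered by $Cs^{-m}$ balls of radius $s$.
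\end{Proof}

The \emph{position} of a tile is $G_i(0)$, which is also the position of its boundary sphere $\d G_i$.

\subsubsection{The spheres at a given scale}\label{atscale}

Put $R_s=\sum_{s_i\le s}[G_i]$. Then $\d R_s=\d T-\sum_{s_i>s}\d[G_i]$ is a finite sum of cells of size $s$. These are the cells of Lemma \ref{bdry}, and those obtained by dividing each face of a larger tile into $(s_i/s)^m$ pieces. Their number is at most
$$Cs^{-m}\Big(1+\sum_{t>s}t^{\alpha-1}\Big)\le Cs^{\alpha-N}.$$
By part 2 of Lemma \ref{local}, $\d R_s$ is the sum of a family $\E_s$ of at most $Cs^{\alpha-N}$ spheres of size $s$, lying within $Cs$ of $\spt R_s$.

Let $\F_s$ consist of the members of $\E_s$, the negatives of the members of $\E_{s/2}$, and the spheres $-\d G_i$ with $s_i=s$. The currents of the members of $\F_s$ add up to zero. Define a measure $\nu_s$ as follows. Put a mass $s^N$ at the position of each member of $\F_s$. Put a further mass $s^N$ at the centre of each dyadic cube of side $s$ which contains the position of a member of some $\F_t$ with $t\le s$. By Lemma \ref{tiles},
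\begin{equation}\label{total}
\nu_s(\R^n)\le Cs^\alpha.
\end{equation}

Let $D$ be a dyadic cube whose side is a scale $\ell\ge s$, and let $D^*=\Nb_{C\ell}(D)$. Let $b(D)$ be $s^m$ times the number of cells of Lemma \ref{bdry} which meet $D^*$. Then
$$\nu_s(D)\le C\|T\|(D^*)+Cs\,b(D).$$
For masses of the first kind this follows from the local count in Lemma \ref{local}, since each cell on a larger tile is a face of a piece of that tile of volume at least $s^N/C$. A mass of the second kind lies within $Cs$ of $\spt T$. So either it is within $Cs$ of a cell of Lemma \ref{bdry}, or (\ref{lower}) applies to a nearby ball of radius $s$.

We have $\sum_Db(D)\le C$ and $b(D)\le C\ell$. Therefore
$$\sum_D\big(\ell^{-N}s\,b(D)\big)^p\ell^N\le C\ell^{m-(m-1)p}\le C.$$
With Lemma \ref{dens}, this gives $\sum_D(\ell^{-N}\nu_s(D))^p\ell^N\le C$. Since $1<N/m<p$, we can interpolate between this bound and (\ref{total}), and we arrive at:

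\begin{Lemma}\label{star}
There is a $\gamma>0$ such that, for all scales $s\le\ell$, with $D$ running over the dyadic cubes of side $\ell$,
$$\Big(\sum_D\big(\nu_s(D)/\ell\big)^{N/m}\Big)^{m/N}\le Cs^{3\gamma}.$$
\end{Lemma}

\subsubsection{The sphere associated to a box}

An \emph{$\ell$-box} is a product $Q$ of half-open intervals with lengths in $[\ell,4\ell]$, where $\ell$ is a scale. Let $T_Q$ be the sum of the tiles positioned in $Q$ with $s_i\le\ell$. We call $Q$ \emph{active} if there is such a tile. For a constant $C_1$, fixed in the next proof, put
$$w_s(Q)=s^{-1}\nu_s\big(\Nb_{C_1s}(\d Q)\big),\qquad W(Q)=\sum_{s\le\ell}s^{-\gamma}w_s(Q).$$
We take $C_1$ so large that $\Nb_{C_1\ell}(\d Q)$ contains every dyadic cube of side $\ell$ which meets $Q$. Then $W(Q)\ge\ell^m$ if $Q$ is active.

\begin{Lemma}\label{box}
If $W(Q)$ is finite, there is a sphere $Y_Q$, positioned within $C\ell$ of $Q$, with $[Y_Q]=\d T_Q$ and $|Y_Q|\le CW(Q)$.
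\end{Lemma}
\begin{Proof}
Let $E_s$ and $Z_s$ be the sums of the currents of those members of $\E_s$ and of $\F_s$, respectively, which are positioned in $Q$. By (\ref{total}), $E_s$ bounds a sum of cones of mass at most $Cs^\alpha$, so $E_s\to0$. Telescoping gives
$$\d T_Q=E_\ell-\sum_{s\le\ell}Z_s.$$
The cycle $E_\ell$ is a sum of at most $\ell^{-m}w_\ell(Q)$ spheres of size $\ell$.

The cycle $-Z_s$ is also the sum of the members of $\F_s$ positioned outside $Q$. Hence $Z_s$ is supported within $Cs$ of $\d Q$. Let $C_1$ be large. By part 1 of Lemma \ref{local}, $Z_s$ is a sum of at most $Cs^{-m}w_s(Q)$ spheres of size $s$ and a simplicial cycle $P$ of mass at most $Cw_s(Q)$. All of these lie within $Cs$ of $\spt Z_s$.

Apply \ref{def} to $P$ at the scales $t$ with $s<t\le\ell$, and put $P_s=P$ and $S_s=0$. Then
$$P=P_\ell+\sum_{s\le t<\ell}(P_t-P_{2t}),\qquad P_t-P_{2t}=\d(S_{2t}-S_t).$$
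By part 2 of Lemma \ref{local}, $P_t-P_{2t}$ is a sum of at most $Ct^{-m}w_s(Q)$ spheres of size $t$, within $Ct$ of $\spt Z_s$. Taking cones gives the same conclusion for $P_\ell$, with $t=\ell$.

We have now written $\d T_Q$ as a sum of spheres, of which at most $Ct^{-m}\sum_{s\le t}w_s(Q)$ have been assigned the size $t$. For $t<\ell$, those of size at most $t$ lie within $Ct$ of $\d Q$, and within $Ct$ of a member of some $\F_s$ with $s\le t$. So, for large $C_1$, they occupy at most $Ct^{-m}w_t(Q)$ dyadic cubes of side $t$, thanks to the masses of the second kind in $\nu_t$. This last bound also holds for $t=\ell$. Lemma \ref{tree} gives a sphere of weight at most
$$C\sum_{t\le\ell}(\ell/t)^\gamma\sum_{s\le t}w_s(Q)\le CW(Q).$$
The series of currents converge absolutely in mass, so rearranging them is legitimate.
\end{Proof}

\subsubsection{Choosing the boxes}

\begin{Lemma}\label{walls}
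There are nested partitions $\Q_\ell$ of $Q_0$ into $\ell$-boxes, with $\Q_1=\{Q_0\}$, such that $\sum_{Q\in\Q_\ell}W(Q)^{N/m}\le C\ell^\gamma$.
\end{Lemma}
\begin{Proof}
Given $Q\in\Q_\ell$, divide each of its sides into at most three equal parts, with lengths in $[3\ell/4,3\ell/2]$. We may move each cutting hyperplane by up to $\ell/8$ and still obtain $(\ell/2)$-boxes. Call the intersection $H$ of such a hyperplane with $\overline Q$ a \emph{wall}. By averaging over its position we can arrange that
$$V(H):=\sum_{s\le\ell}s^{-2\gamma-1}\nu_s\big(\Nb_{C_1s}(H)\big)\le C\sum_{s\le\ell}s^{-2\gamma}\ell^{-1}\nu_s\big(\Nb_{C_1\ell}(Q)\big).$$
By Lemma \ref{star} and Minkowski's inequality, the walls cutting members of $\Q_\ell$ satisfy $(\sum V(H)^{N/m})^{m/N}\le C\ell^\gamma$. We also count the faces of $Q_0$ as walls, with $\ell=1$. For them $V$ is finite, since $\spt T$ lies in the interior of $Q_0$. Thus the sum of $V(H)^{N/m}$ over all walls is finite.

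Each face of a box in $\Q_\ell$ lies in a wall made at a scale at least $\ell$. Bound $W(Q)$ by the sum of the contributions of the $2n$ faces of $Q$. For $s\le\ell$, the $C_1s$-neighbourhoods of the faces of all the boxes in $\Q_\ell$ have bounded overlap. So the faces lying in one wall $H$ contribute at most $C\ell^\gamma V(H)$ in total. Since $N/m>1$,
$$\sum_{Q\in\Q_\ell}W(Q)^{N/m}\le C\sum_H\big(\ell^\gamma V(H)\big)^{N/m}\le C\ell^\gamma,$$
as required.
\end{Proof}

\subsubsection{Assembling the map}

If $T=0$, Theorem \ref{main} follows from Corollary \ref{toM}, so assume that $T\ne0$. Fix a scale $\lambda$ with $A\lambda^\gamma<1$, where $A$ is the constant of Lemma \ref{holes}. The active boxes of $\Q_1,\Q_\lambda,\Q_{\lambda^2},\dots$ form a tree, in which each box has at most $C_\lambda$ children.

Let $Q$ be an $\ell$-box in this tree. Consider the $k_Q$ tiles positioned in $Q$ with $\lambda\ell<s_i\le\ell$. By Lemma \ref{hur} we can add a thin collar to each, so that its boundary sphere is based at the centre of $Q$ and its Lipschitz constant is at most $C\ell$. Place the resulting cubes side by side along the face $I^m\times\{0\}$, and extend by a constant. This gives a map $G_Q\colon I^N\to\R^n$ with the same current and volume as these tiles together, and with
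$$\Lip(G_Q)^m\le Ck_Q\ell^m\le C_\lambda\sum_{\lambda\ell<s\le\ell}\nu_s(Q)/\ell.$$
With $Q'$ running over the children of $Q$, we have
\begin{equation}\label{rel}
[Y_Q]=\d[G_Q]+\sum_{Q'}[Y_{Q'}].
\end{equation}

Let $L_Q$ be the largest of $\ell$, $\Lip(Y_Q)$, $\Lip(G_Q)$ and the $\Lip(Y_{Q'})$. By Lemmas \ref{star}, \ref{box} and \ref{walls}, the sum of $L_Q^N$ over the $j$-th generation of the tree is at most $C_\lambda\lambda^{j\gamma}$. We can therefore define finite numbers $\rho_Q$ by
$$\rho_Q^N=\sum_{j\ge0}A^j\sum_{Q''}L_{Q''}^N,$$
where $Q''$ runs over the descendants lying $j$ generations below $Q$. They satisfy
$$\rho_Q\ge L_Q,\qquad\sum_{Q'}(\rho_{Q'}/\rho_Q)^N\le1/A.$$

Assign the cube $I^N$ to $Q_0$. Once a cube has been assigned to $Q$, perforate it by Lemma \ref{holes}. Make a hole of relative side at least $\rho_{Q'}/\rho_Q$ for each child $Q'$, and assign it to $Q'$. Make one more hole, and put $G_Q$ on it. On the perforated cube put the thin map given by (\ref{rel}) and Corollary \ref{glue}.

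By induction, the cube assigned to $Q$ has side at least $\rho_Q/\rho_{Q_0}$. Only finitely many shapes of perforated cube occur. Hence the maps associated to $Q$ have Lipschitz constant at most $C_\lambda L_Q\rho_{Q_0}/\rho_Q\le C_\lambda\rho_{Q_0}$. By \ref{perf} they define a Lipschitz map $G\colon I^N\to\R^n$, which is thin outside the holes carrying the maps $G_Q$.

Each tile occurs in exactly one $G_Q$. Therefore $[G]=T$ and $\Vol(G)=\M(T)$. Applying Corollary \ref{toM} to $G$ finishes the proof of Theorem \ref{main}.

\subsection{Non-existence in higher codimension}\label{nonex}

\begin{Theorem}\label{counter}
Let $M$ be as in Theorem \ref{main} and let $n\ge N+2$. There is a $C^\infty$ map $f\colon\d M\to\R^n$ which has no Lipschitz extension of least volume.
\end{Theorem}

By orthogonal projection, it suffices to take $n=N+2$. Write points as $(x,w)\in\R^N\times\C$, with $x=(z,y)\in\C\times\R^{N-2}$. Let $B$ be the open unit ball of $\R^N$, and let $U=B(0,3)\subset\R^{N+2}$.

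\begin{Definition}
Let $T$ be a current supported in an open set $V$. A Lipschitz map $F$ on $M$ covers $T$ in $V$ if the restriction of $[F]$ to $V$ is $T$, and the restriction of $F$ to $F^{-1}(V)$ has volume $\M(T)$.
\end{Definition}

In this case the image of the measure $JF\,dx$ equals $\|T\|$ on $V$, by \ref{cv}. Consequently $[F|_E]$ is supported in $\spt T$, for every closed ball $E\subset M$ with $F(E)\subset V$.

\subsubsection{Branched double covers}

Given a non-zero polynomial $h(z)$, let $X_h=\{w^2=h(z)\}\subset\R^{N+2}$. Let $T_h$ be the current of integration over the part of $X_h$ above $B$. By Wirtinger's inequality,
$$\omega=\tfrac i2(dz\wedge d\bar z+dw\wedge d\bar w)\wedge dy,\qquad dy=dy_1\wedge\dots\wedge dy_{N-2},$$
is a calibration. It calibrates exactly the products of a complex line with $\R^{N-2}$. In particular $T_h$ is minimising.

\begin{Lemma}\label{supp}
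Every minimising current $T$ with $\d T=\d T_h$ is supported in $X_h$, and its projection to $\R^N$ is $B$ with multiplicity two.
\end{Lemma}
\begin{Proof}
The projection is determined by its boundary. As $T(\omega)=T_h(\omega)=\M(T)$, the current $T$ is calibrated. The function $g=w^2-h(z)$ vanishes on $\spt\d T$, so
$$T(dg\wedge d\bar g\wedge dy)=\d T(g\,d\bar g\wedge dy)=0.$$
On a calibrated plane, the integrand is a fixed non-zero multiple of the squared norm of the restriction of $dg$. So $dg$ vanishes on almost every tangent plane of $T$. Writing $\omega=d\xi$, we get $\int|g|^2d\|T\|=T(d(|g|^2\xi))=0$.
\end{Proof}

Fix an integer $k\ge1$. Let $v_j(z)$ be a polynomial whose roots are simple and $(1/j)$-dense in the unit disk. Let $h_j=\e_j^2v_j^{2k+1}$, with any $\e_j>0$ such that $|h_j|\le1$ on the disk.

\begin{Lemma}\label{degree}
Let $L>0$. For all large $j$, no $L$-Lipschitz map on $M$ covers in $U$ a minimising current with boundary $\d T_{h_j}$.
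\end{Lemma}
\begin{Proof}
Otherwise there are such maps $F_j$ for infinitely many $j$, and we may assume that they converge uniformly to a map $F$. The currents they cover lie in $\overline{B(0,2)}$. By Lemma \ref{supp}, $[F]$ is non-zero on the form $\chi\,dx_1\wedge\dots\wedge dx_N$, where $\chi$ is supported in $U$ and equals 1 on $B(0,2)$. So there is an interior point $a$, with $F(a)\in U$, at which $x\circ F$ has an invertible differential.

Choose a small closed ball $E$ about $a$, with $F(E)\subset U$, and an open ball $B'\subset\R^N$ whose closure misses $x(F(\d E))$, such that $x\circ F|_E$ has degree $\pm1$ over $B'$. The same holds for $F_j$ when $j$ is large. The current $[F_j|_E]$ is then supported in $X_{h_j}$ and has no boundary above $B'$. Also $B'\subset B$, by the convex hull property.

For large $j$, the ball $B'$ meets $\{v_j=0\}$. The part of $X_{h_j}$ above $B'\setminus\{v_j=0\}$ is a double cover. It is connected, because the roots of $h_j$ have odd order. By the constancy theorem, $[F_j|_E]$ has constant integer multiplicity on it. So the degree of $x\circ F_j|_E$ over $B'$ is even, a contradiction.
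\end{Proof}

\subsubsection{Smoothing the boundary}

For a Lipschitz function $u\colon\overline B\to\C$, let $\gr(u)$ be the current of its graph.

\begin{Lemma}\label{smooth}
Given $k\ge1$ and $L>0$, there are smooth functions $u_1,u_2,u_3\colon\overline B\to\C$, of $C^k$ norm at most 1, with the following property. Put
$$T'=\sum_\pm\big(\gr(\pm u_1)+\gr(\pm u_2)-\gr(\pm u_3)\big).$$
Then no $L$-Lipschitz map on $M$ covers in $U$ a minimising current with boundary $\d T'$.
\end{Lemma}
\begin{Proof}
Let $\chi_1,\chi_2\colon S^1\to[0,1]$ be smooth functions, each vanishing on some arc, with $\max(\chi_1,\chi_2)=1$. Put $\chi_3=\chi_1\chi_2$. Let $\zeta\colon\R\to[0,1]$ be smooth, equal to 0 below $1/2$ and to 1 above 1. For $0<t\le1$ and $a=1,2,3$, define
$$u_a=\e_j\,\zeta(|v_j|/t)\,\chi_a(v_j/|v_j|)\,v_j^{k+1/2},$$
using a branch of the square root on a sector containing the support of $\chi_a$. These functions are smooth, and their $C^k$ norms are at most $C_{j,k}\e_j$, independently of $t$. Choose the $\e_j$ so that these bounds are at most 1 and $|h_j|\le1$ on the disk. Then fix $j$ as in Lemma \ref{degree}.

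At each point, one of $\chi_1,\chi_2$ equals 1 and the other equals $\chi_3$. Hence $T'$ is the graph of the two-valued function $\pm\zeta(|v_j|/t)\sqrt{h_j}$. Its slope is bounded, so $\M(T'-T_{h_j})\to0$ as $t\to0$.

Suppose that the conclusion fails along a sequence $t\to0$, with maps $F_t$ covering minimising currents $T_t$. Then $\M(T_t)\to\M(T_{h_j})$, and $\M(\d T_t)$ is bounded. Along a subsequence, $F_t$ converges to an $L$-Lipschitz map $F$, and $T_t$ converges to a minimising current $T$ with boundary $\d T_{h_j}$. The restriction of $[F]$ to $U$ is $T$. By lower semicontinuity of volume, $F$ covers $T$ in $U$. This contradicts the choice of $j$.
\end{Proof}

\subsubsection{Superposing the examples}

\begin{Proof}[Proof of Theorem \ref{counter}]
The currents $T'$ of Lemma \ref{smooth} lie in $B(0,2)$ and have mass at most $C$. Fix a vector $e$ of large length, to be specified below in terms of $N$. The translate of $\d T'$ by $e$ is the current of a smooth map $\R^m\to\R^{N+2}$ supported in the unit ball, whose $C^k$ norm is at most a constant $C_k$ independent of $L$. Indeed, we compose the six graphs over $\d B$ with fixed smooth maps of degree $\pm1$, place them on disjoint balls, and join each to the origin along a segment.

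Choose disjoint balls $B(\xi_k,\rho_k)$, with $k\ge1$ and $\rho_k\le1$, in a compact part of a chart of $\d M$. Choose $r_k>0$ such that
$$C_kr_k\rho_k^{-k}\le2^{-k},\qquad(|e|+3)\,r_{k+1}\le r_k.$$
Let $f_k$ be the map just described, for the given $k$ and for $L=k/r_k$. Then
$$f(\xi)=\sum_kr_kf_k\big((\xi-\xi_k)/\rho_k\big),$$
extended by zero, is a $C^\infty$ map on $\d M$. We have $[f]=\sum Y_k$, where $Y_k=[r_kf_k]$ is supported in $B(r_ke,2r_k)$.

A minimising current with boundary $\sum_{i\ge k}Y_i$ has mass at most $Cr_k^N$. By (\ref{lower}), it is supported within $Cr_k$ of $B(r_ke,2r_k)\cup B(0,r_k)$. If $|e|$ is large, it is therefore a sum of two minimising currents with disjoint supports, bounded by $Y_k$ and by $\sum_{i>k}Y_i$. By induction and the convex hull property, any minimising current with boundary $[f]$ restricts on $U_k=B(r_ke,3r_k)$ to a minimising current with boundary $Y_k$.

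Suppose that $F$ is a Lipschitz extension of $f$ of least volume. By (\ref{white}), $[F]$ is minimising and $\Vol(F)=\M([F])$. So $F$ covers in each $U_k$ a minimising current with boundary $Y_k$. For $k\ge\Lip(F)$, the map $F/r_k-e$ contradicts Lemma \ref{smooth}.
\end{Proof}

Observe that the codimension entered the proof of Theorem \ref{main} only through Lemma \ref{tiles}. Existence for a smoothly embedded boundary in higher codimension would therefore follow from a tiling with the same two properties. We do not know whether there always is one. Nor do we know whether Theorem \ref{main} holds for all Lipschitz boundary maps, for which (\ref{morrey}) can fail.

\section{Appendix: Technical Lemmas}

The first two lemmas are versions of the Federer--Fleming construction in which we count cells instead of measuring mass. Let $\K$ be either $\K_s$, or a Whitney triangulation of $\R^n\setminus\B$, where $\B$ is a non-empty finite set. The latter is a subdivision of the Whitney cubes into simplices whose diameters are comparable to their distance from $\B$. In both cases the simplices have finitely many shapes up to similarity, and the constants depend only on $n$.

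Let $\Phi$ be a locally finite family of cells in $|\K|$. We call it \emph{adapted} if each $\f\in\Phi$ has a size $s(\f)$ which is comparable to the diameter of every $n$-simplex meeting its image.

In each simplex $\sigma$ of dimension $d>m$, choose a centre $a_\sigma$ in the concentric simplex of half the size. Let $\Psi_\sigma$ be radial projection from $a_\sigma$ to $\d\sigma$ on $\sigma\setminus\{a_\sigma\}$, and the identity on the rest of the $d$-skeleton. Let $\Psi_d$ be the map which performs this projection in all the $d$-simplices. For a cycle $Z$ which is the sum of a subfamily of $\Phi$, put
$$Z^n=Z,\quad Z^{d-1}=\Psi_{d*}Z^d,\quad P(Z)=Z^m,\quad D_\sigma Z=Z^d-\Psi_{\sigma*}Z^d.$$
This makes sense if the centres avoid the successive images of the cells, which have measure zero. We have
$$Z=P(Z)+\sum_\sigma D_\sigma Z.$$
The cycle $D_\sigma Z$ is supported in $\sigma$, and $P(Z)$ is a simplicial cycle by the constancy theorem. Both depend only on the current $Z$, and do so additively. They are supported in the union of the closed simplices meeting $\spt Z$. If $Z$ is supported in the $m$-skeleton, then $D_\sigma Z=0$ and $P(Z)=Z$.

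\begin{Lemma}\label{proj}
Fix $q\in(1,N/m)$. Let $\Phi$ be adapted, and choose the centres independently and uniformly at random. There are random integers $\kappa(\f)\ge1$, with $L^q$ norm at most $C$, having the following property. For $Z$ as above, let $k$ be the sum of $\kappa(\f)$ over those cells of $Z$ which meet a closed simplex containing $\sigma$. If $\dim\sigma>m$, then $D_\sigma Z$ is a sum of at most $Ck$ spheres of size $\diam\sigma$, based at a vertex of $\sigma$. If $\dim\sigma=m$, its multiplicity in $P(Z)$ is at most $Ck$ in absolute value.
\end{Lemma}
\begin{Proof}
Let $\f$ be an adapted cell of size $s$ in the $d$-skeleton, missing the centres of the $d$-simplices. Divide $I^m$ into the maximal dyadic cubes $E$ such that $s\diam E$ is at most the distance from $\f(E)$ to these centres. At distance $r$ from the centres, the local Lipschitz constants of $\Psi_d$ and $\Psi_\sigma$ are at most $C(1+s/r)$. So $\Psi_d\circ\f|_E$ and $\Psi_\sigma\circ\f|_E$, reparametrised by $I^m$, have size $s$.

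If $E\ne I^m$, maximality gives $|\f-a_\sigma|\le Cs\diam E$ on $E$, for some $\sigma$. The number of cubes is therefore at most
\begin{equation}\label{count}
C+C\sum_\sigma\int_{I^m}\frac{s^m\,dx}{|\f(x)-a_\sigma|^m},
\end{equation}
where $\sigma$ runs over the boundedly many $d$-simplices meeting the image of $\f$. Since $mq<N\le d$, Minkowski's inequality shows that (\ref{count}) has bounded $L^q$ norm as a function of the centres.

Iterate from $d=n$ down to $d=N$, and let $\kappa(\f)$ be the total number of cells descending from $\f$. They all lie in the closed simplices meeting $\f$. Conditioning at each step on the centres of higher dimension bounds the $L^q$ norm of $\kappa(\f)$.

A cell which misses the interior of $\sigma$ contributes nothing to $D_\sigma Z$. The assertion about $D_\sigma Z$ follows by taking cones. The assertion about $P(Z)$ follows because a cell of size $s$ has mass at most $Cs^m$.
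\end{Proof}

\begin{Lemma}\label{local}
Let $Z$ be an $m$-cycle which is a finite sum of cells of size $s$.
\begin{enumerate}
\item Let $k$ be the number of these cells within $Cs$ of $\spt Z$. Then $Z$ is a sum of at most $Ck$ spheres of size $s$ and a simplicial cycle in $\K_s$ of mass at most $Cks^m$, all lying within $Cs$ of $\spt Z$.
\item Suppose that $Z=\d R$, where $R$ is an integral current with $\Hm^{N+1}(\spt R)=0$. Then $Z$ is a sum of spheres of size $s$ lying within $Cs$ of $\spt R$. The number of them positioned in any ball $B(x,s)$ is at most
$$C\,\#\{\text{cells meeting }B(x,Cs)\}+Cs^{-N}\|R\|(B(x,Cs)).$$
\end{enumerate}
\end{Lemma}
\begin{Proof}
Repeat the previous proof with $\K=\K_s$, now choosing the centres in order of decreasing dimension. By Markov's inequality we can choose $a_\sigma$ so that the integrals in (\ref{count}), summed over the current cells meeting $\sigma$, are at most $C$ times the number of those cells. At every stage, the number of cells near any point is then at most $C$ times the number of original cells within $Cs$ of it. This proves 1, as simplices far from $\spt Z$ contribute nothing.

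For 2, put $R^n=R$ and $R^{d-1}=\Psi_{d*}R^d$ for $d>N$. When $d>N$, we also require that $a_\sigma\notin\spt R^d$ and that
$$\int_\sigma s^N|x-a_\sigma|^{-N}\,d\|R^d\|\le C\|R^d\|(\sigma).$$
Then $\|R^N\|(\tau)\le C\|R\|(\Nb_{Cs}(\tau))$ for each $N$-simplex $\tau$. Since $a_\tau$ avoids the support of $\d R^N=Z^N$, the current $R^N$ has a constant integer multiplicity $y_\tau$ near $a_\tau$. We require that $|y_\tau|\le Cs^{-N}\|R^N\|(\tau)$. Markov's inequality allows all these requirements to be met together.

The support of $R^N-\sum y_\tau\tau$ avoids the centres. Its image under $\Psi_N$ is an $N$-current in the $m$-skeleton, and so vanishes. Taking boundaries gives $P(Z)=\sum y_\tau\d\tau$, which proves 2.
\end{Proof}

The next lemma breaks a relation among cycles into lighter relations, however concentrated the cells may be.

\begin{Lemma}\label{split}
Fix $q\in(1,N/m)$ and let $0<\eta<1$. Let $W_c$ be finitely many $m$-cycles with $\sum W_c=0$. Suppose that $W_c$ is a sum of $k_c\ge1$ cells which are 1-Lipschitz and lie in the unit ball, and put $k=\sum k_c$. Then there are points $b_1,\dots,b_J\in[-1,1]^n$, with $J\le C_\eta$, and spheres $W_{c,j}$ based at $b_j$, such that
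$$\sum_j[W_{c,j}]=W_c,\qquad\sum_c[W_{c,j}]=0,$$
$$\sum_j\Big(\sum_c|W_{c,j}|\Big)^q\le C\eta^{q-1}k^q+C_\eta,\qquad\sum_c\Big(\sum_j|W_{c,j}|\Big)^q\le C_\eta\sum_ck_c^q.$$
\end{Lemma}
\begin{Proof}
Let $\mu$ be the sum of the images of Lebesgue measure under the $k$ cells. For each of its $n$ marginals, take the quantiles at the positive multiples of $\eta k$. Let $\B$ be the product of these $n$ sets. It has at most $\eta^{-n}$ points, and it meets every closed axis-parallel cube of measure greater than $\eta k$. So every simplex of the Whitney triangulation $\K$ of $\R^n\setminus\B$ has measure at most $\eta k$.

For each cell $\f$, divide $\f^{-1}(\R^n\setminus\B)$ into the maximal dyadic cubes $E$ with $\diam E\le\dist(\f(E),\B)$. The restrictions to these cubes form an adapted family $\Phi$, in which $s(\f|_E)^m$ is the measure of $E$. The set $\f^{-1}(\B)$ contributes nothing to $[\f]$. All the series of currents below converge absolutely in mass.

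Apply Lemma \ref{proj}. Let $w_c$ be the sum of $\kappa(\f)s(\f)^m$ over the members of $\Phi$ coming from $W_c$. Let $x_\sigma$ be the same sum over the members meeting a closed simplex containing $\sigma$. Then $\|w_c\|_q\le Ck_c$, $\|x_\sigma\|_q\le C\eta k$ and $\sum_\sigma\|x_\sigma\|_q\le Ck$. Hence we can fix the centres so that
\begin{equation}\label{three}
\sum w_c^q\le C\sum k_c^q,\qquad\sum x_\sigma\le Ck,\qquad\sum x_\sigma^q\le C\eta^{q-1}k^q.
\end{equation}

By a \emph{relation} we mean a finite family of spheres, based at a common point of $\B$, whose currents add up to zero, each sphere being labelled by some $c$. Its weight is the sum of their weights. We construct relations of two kinds, so that the spheres labelled $c$ add up to $W_c$, and we sort the relations into groups with a common base point.

\emph{First kind.} We have $\sum_cD_\sigma W_c=0$. Moving base points to a nearest point of $\B$ turns this into a relation of weight at most $Cx_\sigma$. Each $\sigma$ with $x_\sigma>\eta k$ forms a group by itself. For each base point, sort the other $\sigma$ into groups with $\sum x_\sigma\le2\eta k$, all but one of which have $\sum x_\sigma\ge\eta k$. By (\ref{three}) there are at most $C_\eta$ groups, and the $q$-th powers of their weights add up to at most $C\eta^{q-1}k^q$.

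\emph{Second kind.} Write $P(W_c)=\sum y_{c,\sigma}\sigma$, so that $\sum_\sigma|y_{c,\sigma}|(\diam\sigma)^m\le Cw_c$. Move each vertex of $\K$ linearly to a nearest point of $\B$, and extend affinely over the simplices. An $m$-simplex $\sigma$ sweeps out a prism, whose boundary is a sphere of size $\diam\sigma$. The cycle $P(W_c)$ is the sum of these spheres, with coefficients $y_{c,\sigma}$, and of a finite simplicial cycle on the abstract vertex set $\B$, realised affinely.

Next take a closest pair of points of $\B$, move one onto the other, and repeat until one point is left. At each of these steps an $m$-simplex moves by at most its own diameter. So its prism has size equal to that diameter, and the sum $\sum|y_\sigma|(\diam\sigma)^m$ for the remaining cycle grows by a bounded factor. In the end we have
$$P(W_c)=\sum_ez_{c,e}[e],\qquad\sum_e|z_{c,e}|\,|e|\le C_\eta w_c.$$
The spheres $e$ do not depend on $c$, and can be based in $\B$. Those which occur have $|e|\le C_\eta$. The integers $z_{c,e}$ are linear in $P(W_c)$, so $\sum_cz_{c,e}=0$. The copies of $e$ and $-e$ can therefore be paired into relations. These have weight at most $C_\eta$ each, and total weight at most $C_\eta k$.

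For each base point, sort these relations into $J'$ groups, each of weight at most $C_\eta(k/J'+1)$. If $J'$ is large enough in terms of $\eta$, the $q$-th powers of all these weights add up to at most $\eta^{q-1}k^q+C_\eta$.

Finally, let $W_{c,j}$ be the sum of the spheres labelled $c$ in the $j$-th group. The first estimate has been proved. The second follows from $\sum_j|W_{c,j}|\le C_\eta w_c$ and (\ref{three}).
\end{Proof}

\begin{Lemma}\label{tree}
Let $\ell$ be a scale, and let $\f_i$ be countably many spheres positioned in a ball $B(b,C\ell)$. Suppose that $\f_i$ has size $s_i$, where $s_i\le\ell$ is a scale. Call a dyadic cube of side $t$ occupied if it contains the position of some $\f_i$ with $s_i\le t$. Let $k(t)$ be the number of occupied cubes of side $t$ plus the number of $i$ with $s_i=t$. Let $\gamma>0$. If
$$w=\sum_{t\le\ell}(\ell/t)^\gamma\,k(t)\,t^m$$
is finite, there is a sphere based at $b$ with current $\sum[\f_i]$ and weight at most $C_\gamma w$.
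\end{Lemma}
\begin{Proof}
By the Arzel\`a--Ascoli theorem it suffices to treat finite families. By \ref{ops} there is a constant $C_0$ such that, if we move the base points of some spheres $\psi$ by at most $\sqrt n\,t$ and add them, the result has weight at most $C_0\sum(|\psi|+t^m)$. Choose a scale $\lambda<1$ with $\lambda^{-\gamma}\ge C_0$.

We define a sphere $\f_D$ for each occupied cube $D$ of side $t=\lambda^j\ell$, starting with the smallest cubes. It is the sum, based at the centre of $D$, of the $\f_{D'}$ for the occupied subcubes $D'$ of side $\lambda t$, and of the $\f_i$ positioned in $D$ with $\lambda t<s_i\le t$. If $a_j$ is the total weight of the $\f_D$ with $D$ of side $\lambda^j\ell$, then
$$a_j\le C_0a_{j+1}+C_\gamma\sum_{\lambda^{j+1}\ell\le t\le\lambda^j\ell}k(t)t^m.$$
Since $C_0^j\le\lambda^{-\gamma j}$, this gives $a_0\le C_\gamma w$. The required sphere is the sum of the $\f_D$ with $D$ of side $\ell$.
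\end{Proof}

\end{document}
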